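\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\osc}{osc}
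\DeclareMathOperator{\ex}{ex}

\title[Perimeter and volume of sub-Riemannian balls]{Perimeter and volume of sub-Riemannian balls at every radius}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, on any smooth sub-Riemannian manifold, balls of every radius have locally finite perimeter, and that the perimeter of a small ball is comparable to its volume divided by its radius. Small balls have the annular decay property with the optimal exponent one, and their volume is semiconcave in the radius, with a H\"older modulus. On an equiregular manifold of Hausdorff dimension $Q$, every sphere has locally finite $(Q-1)$-dimensional measure. Nothing is assumed on the step or on abnormal minimizers, and the upper bounds hold for neighborhoods of arbitrary compact sets. The main tool is a straightening theorem for long geodesics in free Carnot groups.
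\end{abstract}

\maketitle

\section{Introduction and statement}

On a Riemannian manifold, a thin annulus can be pushed towards its center along geodesics, with a loss of volume controlled by the curvature. For this reason the volume of a ball is a locally Lipschitz function of the radius, and every ball has finite perimeter. For neighborhoods of an arbitrary compact subset of $\R^n$, the same principle is expressed by Kneser's inequality \cite{Kneser,Stacho}.

No such control is available for a general sub-Riemannian structure. The coarea formula shows that balls have finite perimeter for \emph{almost every} radius \cite{GN96,MSC}. The doubling property gives the \emph{annular decay} estimate
\begin{equation}\label{eq:AD}
 \mu\bigl(B(q,r)\setminus B(q,r-h)\bigr)\leq C(h/r)^{\delta}\mu(B(q,r))
\end{equation}
with a small exponent $\delta>0$ \cite{Buckley,CM,Tessera}. Neither fact excludes exceptional radii at which the sphere is a fractal of codimension less than one. To our knowledge, it has remained open whether all balls have finite perimeter, and whether \eqref{eq:AD} holds with $\delta=1$.

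Positive answers are known under additional hypotheses. For balls in Carnot groups they follow from homogeneity. They also follow from a measure contraction property \cite{Ohta}. This property holds, for example, on compact analytic manifolds of step two \cite{BR}, but it can fail \cite{BorzaRizzi}, even in step two and in the absence of abnormal minimizers \cite{RizziZhang}.

We answer both questions affirmatively for all smooth structures. Let $M$ be a connected manifold with a smooth positive measure $\mu$, and let $X_1,\ldots,X_m$ be smooth bracket-generating vector fields, whose rank may vary. We write $d$ for their Carnot--Carath\'eodory distance, and $B(q,r)$, $S(q,r)$ for open balls and spheres. For a nonempty closed set $A\subset M$, put
\[
 d_A:=d(A,\cdot),\qquad V_A(r):=\mu\{d_A\leq r\}.
\]

\begin{theorem}\label{thm:volume}
For every compact set $\cK\subset M$ there exist $C,r_*,\kappa>0$ such that, for every nonempty compact set $A\subset\cK$, every $0<r\leq r_*$ and every $0<h\leq r/2$,
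\begin{align}
 V_A(r+h)-V_A(r-h)&\leq C\,\frac hr\,V_A(r),\label{eq:lip}\\
 V_A(r+h)-2V_A(r)+V_A(r-h)&\leq C\Bigl(\frac hr\Bigr)^{1+\kappa}V_A(r).\label{eq:conc}
\end{align}
\end{theorem}

Since $A$ is arbitrary, Theorem~\ref{thm:volume} can be localized near any point of a sphere. Below, $P$ is the horizontal perimeter and $\cH$ is the Hausdorff measure of codimension one; see Section~\ref{sec:measure}.

\begin{theorem}\label{thm:spheres}
For every compact set $\cK\subset M$ there exist $C,r_*>0$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let $A\subset M$ be closed and nonempty, let $r>0$, and let $q\in\cK$ satisfy $d_A(q)=r$. Then, for $0<\rho\leq\min\{r/2,r_*\}$,
\[
 P\bigl(\{d_A<r\};B(q,\rho)\bigr)+\cH\bigl(\{d_A=r\}\cap B(q,\rho)\bigr)\leq C\,\frac{\mu(B(q,\rho))}{\rho}.
\]
\item For $q\in\cK$ and $0<r\leq r_*$, both $P(B(q,r);M)$ and $\cH(S(q,r))$ lie between $C^{-1}\mu(B(q,r))/r$ and $C\mu(B(q,r))/r$.
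\end{enumerate}
\end{theorem}

\begin{remark}[Dimension of spheres]
If the structure is equiregular, of Hausdorff dimension $Q$, then $\cH$ is locally comparable to the Hausdorff measure $\cH^{Q-1}$. Thus every sphere has locally finite $\cH^{Q-1}$ measure, and $\cH^{Q-1}(S(q,r))$ is comparable to $r^{Q-1}$ for small $r$.
\end{remark}

\begin{remark}[Large radii]
Suppose that $M$ is complete and $A$ is compact. For $r'<r$, the set $\{d_A\leq r\}$ is the closed $(r-r')$-neighborhood of the compact set $\{d_A\leq r'\}$. Hence $V_A$ is locally Lipschitz, and locally semiconcave with a H\"older modulus, on all of $(0,\infty)$. It need not be differentiable, as a circle shows.
\end{remark}

The proof rests on two results in a free Carnot group. Proposition~\ref{prop:straight} shows that a long geodesic, however irregular, can be rerouted at a negligible cost so that it ends with a long straight segment. The endpoint moves, but much less than the length of the segment. Such a segment is in general abnormal, so it bounds the distance from above only in some directions. Proposition~\ref{prop:count} compares the segments attached to different points of a thin annulus. It shows that, outside a polynomially small set, the distance has an approximate linear upper bound in \emph{all} directions. This is enough to prove an inequality of Kneser type with summable errors.

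Restrictions on abnormal minimizers give stronger regularity of the distance and of its level sets, in charts; see \cite{CR,Rifford} and \cite[Chapter~12]{ABB}. Perimeter bounds for reachable sets of nondegenerate systems were proved in \cite{CC}, and estimates of the form (i) for domains with regular boundary in \cite{CG}. Our correction of endpoints by commutators follows Leonardi--Monti \cite{LM} and Hakavuori--Le Donne \cite{HL16,HL23}, who also relate its failure to confinement near a hyperplane. The use of measure-splitting theorems to rearrange geodesics goes back to Burago \cite{Burago}. Lemma~\ref{lem:decay} is an improvement of flatness in the spirit of De Giorgi, carried out on an intrinsic Lipschitz graph \cite{FS}. It exploits the distortion of vertical directions that underlies the collapse phenomenon of \cite{CK}.

\subsection{Closing thoughts}
The proof of Proposition~\ref{prop:straight} is by compactness, and gives no value for $\kappa$. We do not know whether \eqref{eq:conc} holds with $\kappa=1$, as it does in the Riemannian case. We also use that the norm on controls is Euclidean, and we do not treat general sub-Finsler structures.

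\section{Preliminaries}

The letter $C$ denotes positive constants that may change from line to line.

\subsection{Measure and perimeter}\label{sec:measure}

For a Borel set $E$ and an open set $\Omega$, define
\begin{align*}
 P(E;\Omega)&:=\sup\Bigl\{\int_E\operatorname{div}_\mu\Bigl(\sum_i\varphi_iX_i\Bigr)\dd\mu:\ \varphi\in C_c^\infty(\Omega;\R^m),\ |\varphi|\leq1\Bigr\},\\
 \cH(E)&:=\lim_{h\downarrow0}\ \inf\Bigl\{\sum_i\frac{\mu(B(q_i,\rho_i))}{\rho_i}:\ E\subset\bigcup_iB(q_i,\rho_i),\ \rho_i\leq h\Bigr\}.
\end{align*}
The following facts hold uniformly for centers in a compact set and for small radii. The measure $\mu$ is doubling, and $d(q,q')\leq C|q-q'|^{1/s_0}$ in charts, where $s_0$ bounds the step \cite{NSW}. Balls support the $L^1$ Poincar\'e inequality and the relative isoperimetric inequality \cite{Jerison,GN96}. Moreover, the horizontal gradient $Xf=(X_1f,\ldots,X_mf)$ of a $d$-Lipschitz function is bounded almost everywhere by its local Lipschitz constant \cite{GN98}.

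\subsection{Free Carnot groups}

Adding a zero vector field if necessary, we assume $m\geq2$. Let $G$ be the free Carnot group of rank $m$ and step $s\geq2$, with Lie algebra $\fg$, identity $1$, dilations $\delta_r$, Haar measure $\vol$ and homogeneous dimension $D$. Its first layer is the Euclidean space $\R^m$, with basis $e_1,\ldots,e_m$. We denote by $d_G$ the left-invariant Carnot--Carath\'eodory distance and by $\B(g,r)$ its closed balls, and we set $|g|:=d_G(1,g)$ and $\B(r):=\B(1,r)$. Fix a Euclidean norm on $\fg$ and put $\|g\|:=\|\log g\|$. Then
\begin{equation}\label{eq:ballbox}
 |g|\leq C\max\{\|g\|,\|g\|^{1/s}\},\qquad \|g\|\leq C\max\{|g|,|g|^s\}.
\end{equation}
Let $\pi:G\to\R^m$ be the abelianization, and set $\ell_v(g):=\langle v,\pi(g)\rangle$ for $v\in\R^m$.

Let $n\in\R^m$ be a unit vector. An \emph{$n$-line} is a set $g\exp(\R n)$. For $E\subset G$, let $\nu_n(E)$ be the Haar measure of the projection of $E$, along $n$-lines, to a coset of $\ker\ell_n$. It does not depend on the coset. We normalize it so that $\vol$ is the product of $\nu_n$ and of length along $n$-lines.

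Since $G$ is free, every linear automorphism of $\R^m$ extends to an automorphism of $G$ commuting with dilations, and orthogonal maps extend to isometries. For $0<\tau\leq1$, let $\Phi_{n,\tau}$ be the automorphism that fixes $n$ and multiplies $n^\perp$ by $\tau$. It multiplies $\vol$ and $\nu_n$ by the same factor, and
\begin{equation}\label{eq:Phi}
 |g|\leq|\Phi_{n,\tau}^{-1}g|\leq|g|/\tau.
\end{equation}

\begin{lemma}\label{lem:open}
There exist $o\in G$ with $\pi(o)=e_1$ and $c_0>0$ such that
\[
 |g|\leq\ell_{e_1}(g)+\tau^2r/32\qquad\text{whenever }\ \Phi_{e_1,\tau}^{-1}g\in\delta_r\B(o,2c_0),\quad r>0,\quad 0<\tau\leq1.
\]
\end{lemma}

\begin{proof}
For large $N$, the polynomial map $(w_1,\ldots,w_N)\mapsto\exp(w_1/2N)\cdots\exp(w_N/2N)$ from $(\R^m)^N$ to $G$ is onto, so it is a submersion on a dense open set. Pick a point of this set close to $(e_1,\ldots,e_1)$, and view it as a control on $[0,1/2]$. Extend it by a constant on $[1/2,1]$, so that its endpoint $o$ satisfies $\pi(o)=e_1$. Every $z$ near $o$ is then the endpoint of a control $w^1e_1+w^\perp$ with $w^1\geq1/2$ and $|w^\perp|^2\leq1/32$. Therefore
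\[
 |\Phi_{e_1,\tau}z|\leq\int_0^1\sqrt{(w^1)^2+\tau^2|w^\perp|^2}\,\dd t\leq\ell_{e_1}(z)+\tau^2/32.
\]
The statement follows by dilation.
\end{proof}

\subsection{The approximate action}

Let $\cK'\subset M$ be compact, let $s_0$ bound the step near $\cK'$, and take $s:=2s_0$. Let $\Xi$ be the linear map on $\fg$ that sends each iterated bracket of the $e_i$ of length at most $s$ to the same bracket of the $X_i$. For small $g\in G$, denote by $q\cdot g$ the image of $q$ under the time-one flow of $\Xi(\log g)$. The next lemma is standard; compare \cite{RS,Strichartz}.

\begin{lemma}\label{lem:action}
For $q\in\cK'$, for small $\rho$, and for $g,g'\in\B(\rho)$, the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If a control of $L^1$ norm at most $\rho$ steers $1$ to $g$ in $G$, then it steers $q$ to a point of $M$ at distance at most $C\rho^2$ from $q\cdot g$.
\item $d((q\cdot g)\cdot g',q\cdot(gg'))\leq C\rho^2$ and $d(q\cdot g,q\cdot g')\leq d_G(g,g')+C\rho^2$.
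\item The map $q\mapsto q\cdot g$ has inverse $q\mapsto q\cdot g^{-1}$, and its Jacobian with respect to $\mu$ is $1+O(\rho)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Up to an error $O(\rho^{s+1})$, the value of a smooth function $f$ at the end of the trajectory is $\sum_{|I|\leq s}c_IX_If(q)$, where the $c_I$ are the iterated integrals of the control. These are the coefficients of $\exp(\log g)$ in the truncated tensor algebra, so $f(q\cdot g)$ has the same expansion. The two points in (i) thus differ by $O(\rho^{s+1})$ in charts. Concatenating controls, we see that the same is true of $(q\cdot g)\cdot g'$ and $q\cdot(gg')$. Since $s=2s_0$, this proves (i) and the first part of (ii), and these imply the second part. Assertion (iii) is a property of flows.
\end{proof}

\subsection{Dyadic cubes}\label{sec:cubes}

Let $(\Gamma,d,\nu)$ be a complete metric measure space in which balls of any radius $r$ have measure comparable to $r^{D-1}$. By \cite[Theorem~11]{Christ}, there exist $\theta_0\in(0,1)$ and $C,\varsigma>0$, depending only on $D$ and on the comparison constants, and for each $k\in\mathbb Z$ a family of disjoint open sets, the \emph{cubes of size $\theta_0^k$}, with the following properties. Each family covers $\Gamma$ up to a null set, and a cube is either contained in, or disjoint from, any cube of larger size. A cube $\sQ$ of size $r$ has diameter at most $Cr$, contains a ball of radius $r/C$, and satisfies
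\begin{equation}\label{eq:smallbdry}
 \nu\{x\in\sQ:d(x,\Gamma\setminus\sQ)\leq tr\}\leq Ct^\varsigma\nu(\sQ),\qquad t>0.
\end{equation}

\section{Straightening long geodesics}

In the applications, the curve $x$ below runs from a point of a sphere towards the center. Note that the displacement $\beta$ may be large, while the error in \eqref{eq:straight} is small.

\begin{proposition}[Straightening]\label{prop:straight}
For every $\eta\in(0,1)$ there exist $J\in\mathbb N$ and $\Lambda_0$ with the following property. Let $\Lambda\geq\Lambda_0$, and let $x:[0,\Lambda]\to G$ be a horizontal curve of unit speed with $x(0)=1$ and $|x(\Lambda)|\geq\Lambda-1$. Then there exist $j\in\{2,\ldots,J\}$, a unit vector $v\in\R^m$ and $\beta\in G$ such that, with $R:=\Lambda^{1/j}$, we have $|\beta|\leq R^\eta$ and
\begin{equation}\label{eq:straight}
 d_G(x(\Lambda),\xi)\leq\Lambda+\ell_v(\xi)+\Lambda^{-1/J}\qquad\text{for all }\xi=\beta\exp(-tv),\quad 0\leq t\leq R.
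\end{equation}
\end{proposition}

The \emph{width} of a continuous curve $f:\cI\to\R^k$ on a compact interval is $w:=\min_{|e|=1}\osc_{\cI}\langle e,f\rangle$. Suppose that $w>0$, and choose $t_0<\cdots<t_k$ so that the simplex with vertices $f(t_p)$ has maximal volume. All points of the curve then have barycentric coordinates in $[-1,1]$. The convex hull of $f(\cI)-f(\cI)$ contains the ball of radius $w$, so every $z\in\R^k$ can be written as
\begin{equation}\label{eq:simplex}
 z=\sum_{p=1}^kc_p\bigl(f(t_p)-f(t_0)\bigr),\qquad |c_p|\leq2|z|/w.
\end{equation}
We shall modify a curve by replacing some of its arcs with copies of other arcs whose endpoints match. The following lemma, proved in Appendix~\ref{app:split}, describes the displacements that can be obtained in this way.

\begin{lemma}\label{lem:split}
For all $k,n\in\mathbb N$ there exist $I\in\mathbb N$ and $K_0$ such that the following holds for $K\geq K_0$. Let $\rho_0,\ldots,\rho_I>0$ satisfy $K\rho_i\leq\rho_{i+1}\leq e^K\rho_i$. Let $f:\cI\to\R^k$ be a Lipschitz curve of width at least $K^3\rho_I$, and let $\chi$ be a coloring of $\cI$ with at most $K^n$ colors. Then there is $i<I$ with this property. For every $z\in\R^k$ with $|z|\leq\rho_{i+1}$ there exist $N\leq K^3$ and times
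\[
 t_1\leq t_1'\leq t_2\leq\cdots\leq t_N\leq t_N',\qquad \tau_p\leq\tau_p'\quad(1\leq p\leq N),
\]
such that $\chi(t_p)=\chi(\tau_p)$, $\chi(t_p')=\chi(\tau_p')$, and
\begin{equation}\label{eq:split}
 \Bigl|z-\sum_{p=1}^N\bigl(f(t_p')-f(t_p)-f(\tau_p')+f(\tau_p)\bigr)\Bigr|\leq k\rho_i.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:straight}]
Suppose that the statement fails for some $\eta$. For each $n$, choose a counterexample $x_n$ with $J=n$ and $\Lambda_n\geq n$. Fix a nonprincipal ultrafilter and work in the ultrapower ${}^*\R$. Thus numbers, points and curves are sequences indexed by $n$, and assertions about them hold for almost every $n$. We write $\Lambda=(\Lambda_n)$ and $x=(x_n)$. The exponents $a,b,c,B$ and their variants are ordinary positive reals. It suffices to obtain the conclusion for $x$ with ordinary integers $j$ and $J$, since it then holds for almost every $x_n$ with $J=n$.

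Call $z\in{}^*\R$ \emph{tame} if $|z|\leq\Lambda^a$ for every $a>0$, and \emph{negligible} if $|z|\leq\Lambda^{-a}$ for some $a>0$. Tame numbers form a convex subring, whose maximal ideal consists of the negligible ones. Let $\kk\supset\R$ be a maximal subfield of this ring. Numbers algebraic over $\kk$ are tame, so $\kk$ is real closed. Every tame $z$ is the sum of an element of $\kk$ and a negligible number. Indeed, otherwise the class of $z$ in the ordered residue field would be transcendental over $\kk$, and $\kk(z)$ would be a larger field of tame numbers. No nonzero element of $\kk$ is negligible. The purpose of $\kk$ is that linear algebra over $\kk$ produces only tame constants.

We record length in an extra coordinate. Let $\widehat G:=G\times\R$, with $|(g,t)|:=|g|+|t|$, and let $l:\widehat G\to\R$ be the second projection. The maps $\pi$ and $\ell_v$ act on the first factor. Set
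\[
 y(t):=(x(t),-t),\qquad \ex(g,t):=|g|-t.
\]
The function $\ex$ is subadditive, and $\ex(y(t')^{-1}y(t))\leq0$ for $t\leq t'$. We say that $h\in\widehat G$ is \emph{realized on $[T_1,T_2]$ at cost $\varepsilon$} if
\[
 \ex\bigl(y(T_2)^{-1}\,h\,y(T_1)\bigr)\leq\varepsilon.
\]
This property persists when the interval is enlarged. If $h_1$ is realized on $[T_1,T_2]$ and $h_2$ on $[T_2,T_3]$, then $h_2h_1$ is realized on $[T_1,T_3]$, and the costs add up. The element $y(t)zy(t)^{-1}$ is realized on $[t,t]$ at cost $|z|$. Finally, if $h$ has first component $g$ and is realized on $[T,\Lambda]$ at cost $\varepsilon$, then
\begin{equation}\label{eq:realized}
 d_G(x(\Lambda),g\,x(t))\leq\Lambda+l(h)-t+\varepsilon,\qquad 0\leq t\leq T.
\end{equation}

\emph{1. A minimal subgroup.}
Consider the subgroups $S=\exp\fs$ of $\widehat G$, with $\fs$ a subalgebra defined over $\kk$, for which there is $a_0\in(0,1]$ such that $y([0,\Lambda^{a_0}])$ lies within tame distance of $S$. The group $\widehat G$ is one of them. Fix one of least dimension, together with $a_0$. It is nontrivial, because $l(y(t))=-t$.

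A weak Malcev basis through $\fs$ \cite[Sections~1.1--1.2]{CorwinGreenleaf}, chosen over $\kk$, decomposes each element of $\widehat G$ as a product of an element of $S$ and a representative of its right coset. Both factors are polynomial functions with coefficients in $\kk$. Hence
\[
 y(t)=\sigma(t)\zeta(t),\qquad \sigma(t)\in S,\qquad \sup_{t\leq\Lambda^{a_0}}|\zeta(t)|\ \text{ tame}.
\]
There is an ordinary constant $C_0$ such that, whenever $T=\Lambda^a$, we have $\|\sigma(t)\|\leq T^{C_0}$ for $t\leq T$, and any product of at most $T$ elements of norm $\|\cdot\|\leq T$ has norm at most $T^{C_0}$. Let $S^i=\exp\fs^i$ be the lower central series, with $S^1=S$. Identify $S/S^2$ with ${}^*\R^k$ by a basis over $\kk$, and denote the projection by $h\mapsto\bar h$.

We claim that, for $a\leq a_0$, the width of $\bar\sigma$ on $[0,\Lambda^a]$ is not tame. Otherwise $\langle e,\bar\sigma\rangle$ has a tame bound on this interval for some unit vector $e$. Let $e_0\in\kk^k$ differ from $e$ by a negligible vector. Since $\|\sigma\|$ grows polynomially, $\langle e_0,\bar\sigma\rangle$ has a tame bound on $[0,\Lambda^{a'}]$ for small $a'$. Choose $Z\in\fs$ over $\kk$ with $\langle e_0,\overline{\exp Z}\rangle=1$. On that interval, $\sigma(t)\exp(-\langle e_0,\bar\sigma(t)\rangle Z)$ is within tame distance of $y(t)$, and it belongs to the kernel of $h\mapsto\langle e_0,\bar h\rangle$. This contradicts minimality.

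Discarding a short initial interval, we conclude that for every $a\leq a_0$ there is $c>0$ such that
\begin{equation}\label{eq:width}
 \bar\sigma\text{ has width at least }\Lambda^{2c}\text{ on }[\Lambda^b,\Lambda^a]\text{ for all sufficiently small }b.
\end{equation}

\emph{2. Realizing commutators.}
We prove the following assertion for $i\geq2$, by downward induction. For every $a\leq a_0$ there is $b\in(0,a)$ such that each $h\in S^i$ with $\|h\|\leq\Lambda^b$ is realized on $[\Lambda^b,\Lambda^a]$ at cost $\Lambda^{-b}$.

This is clear for $i>s$. Given $i$ and $a$, let $b'$ be the exponent obtained for $i+1$. Choose $a'$ much smaller than $b'$, let $c$ be given by \eqref{eq:width} for $a'$, and take $b$ much smaller than $c$ and $a'$. Choose $t_0<\cdots<t_k$ in $[\Lambda^b,\Lambda^{a'}]$ as in \eqref{eq:simplex}. The bracket induces a surjection $(\fs/\fs^2)\otimes\fs^{i-1}\to\fs^i/\fs^{i+1}$ defined over $\kk$. We can therefore write
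\[
 \log h\equiv\sum_{p=1}^k[\bar\sigma(t_p)-\bar\sigma(t_0),Y_p]\pmod{\fs^{i+1}},\qquad Y_p\in\fs^{i-1},\quad\|Y_p\|\leq\Lambda^{-c}.
\]
Put $z_p:=\exp Y_p$ for $p\geq1$, put $z_0:=(z_k\cdots z_1)^{-1}$, and set
\[
 h_1:=\bigl(\sigma(t_k)z_k\sigma(t_k)^{-1}\bigr)\cdots\bigl(\sigma(t_0)z_0\sigma(t_0)^{-1}\bigr).
\]
Modulo $S^{i+1}$, the factor of index $p$ is the product of $z_p$ and of the central element $\exp[\bar\sigma(t_p),\log z_p]$. Since $\log z_0\equiv-\sum_pY_p$ modulo $\fs^i$, it follows that $hh_1^{-1}\in S^{i+1}$.

The factor of index $p$ is realized on $[t_p,t_p]$ at cost $|\zeta(t_p)^{-1}z_p\zeta(t_p)|\leq\Lambda^{-c/(2s)}$, by \eqref{eq:ballbox}. Our choice of $a'$ ensures that $\|hh_1^{-1}\|\leq\Lambda^{b'}$, so $hh_1^{-1}$ is realized on $[\Lambda^{b'},\Lambda^a]$ at cost $\Lambda^{-b'}$. Composing these realizations proves the assertion.

\emph{3. Realizing the abelianization.}
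We claim that for every $B\geq1$ there exist $a,c>0$, with $Ba\leq a_0$, such that the following holds. If $|z|\leq\Lambda^{Ba}$, then there is $z'$ with $|z'-z|\leq\Lambda^a$ such that
\begin{equation}\label{eq:all}
 \text{each }h\in S\text{ with }\bar h=z',\ \|h\|\leq\Lambda^{Ba}\text{ is realized on }[\Lambda^{Ba},\Lambda]\text{ at cost }\Lambda^{-c}.
\end{equation}

Let $b$ be given by Step~2 for $S^2$ and $a_0$, and put $T:=\Lambda^{a'}$ with $a'$ much smaller than $b$. By \eqref{eq:width}, there is $c'\in(0,a')$ such that $\bar\sigma$ has width at least $\Lambda^{c'}$ on $\cI:=[\Lambda^{c'},T]$. Let $I$ be given by Lemma~\ref{lem:split} with $n=6(D+1)$. Set
\[
 K:=\Lambda^c,\qquad\rho_i:=K^{(2B)^i},
\]
where $c$ is so small that $K^3\rho_I\leq\Lambda^{c'}$. The ball of tame radius containing $\zeta(\cI)$ can be divided into at most $K^n$ sets of diameter at most $K^{-5}$. Color $t\in\cI$ by the set containing $\zeta(t)$. Apply Lemma~\ref{lem:split} to $\bar\sigma$, and define $a$ by $\Lambda^a=\rho_i^2$, so that $\Lambda^{Ba}=\rho_{i+1}$.

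Given $z$, let $z'$ be the sum in \eqref{eq:split}, and put $h_p:=\sigma(t_p')\sigma(\tau_p')^{-1}\sigma(\tau_p)\sigma(t_p)^{-1}\in S$. The identity
\[
 y(t_p')^{-1}h_p\,y(t_p)=\bigl(\zeta(t_p')^{-1}\zeta(\tau_p')\bigr)\bigl(y(\tau_p')^{-1}y(\tau_p)\bigr)\bigl(\zeta(\tau_p)^{-1}\zeta(t_p)\bigr)
\]
shows that $h_p$ is realized on $[t_p,t_p']$ at cost $2K^{-5}$. Thus $h_*:=h_N\cdots h_1$ is realized on $\cI$ at cost $2K^{-2}$, and $\bar h_*=z'$. For $h$ as in \eqref{eq:all}, we have $hh_*^{-1}\in S^2$, and $\|hh_*^{-1}\|\leq\Lambda^b$ by the choice of $a'$. By Step~2, this element is realized on $[\Lambda^b,\Lambda]$ at cost $\Lambda^{-b}$. The total cost is at most $K^{-1}$, which proves the claim.

Observe that $z'-z=\bar\beta_0$ for some $\beta_0\in S$ with $\|\beta_0\|\leq\Lambda^{2a}$.

\emph{4. The direction of the curve.}
Let $Z\in\fs$ have coordinates in $\kk$. Apply Step~3 with a large $B$, with $t:=\Lambda^{4a}$ and with $z:=\overline{\exp(tZ)}$. Then \eqref{eq:all} applies to $h:=\exp(tZ)\beta_0$. If $g$ is the first component of $h$, then \eqref{eq:realized} at time $0$ and the hypothesis $|x(\Lambda)|\geq\Lambda-1$ give
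\[
 -l(h)\leq|g|+2.
\]
Up to negligible errors, $l(h)/t=l(Z)$ and $|g|/t=|\delta_{1/t}g|=|\pi(Z)|$. Both $l(Z)$ and $|\pi(Z)|$ belong to $\kk$, so $-l(Z)\leq|\pi(Z)|$. The same holds for $-Z$. Consequently there is $v\in\kk^m$ with
\[
 |v|\leq1,\qquad l=\ell_v\quad\text{on }S.
\]
It follows that $t+\ell_v(x(t))=(\ell_v-l)(\zeta(t))$ is tame for $t=\Lambda^{a_0}$. This number is at least $t(1-|v|)$, and $1-|v|\in\kk$, so $|v|=1$. If $w$ is the control of $x$, we obtain that
\begin{equation}\label{eq:defect}
 \int_0^{\Lambda^{a_0}}|w+v|^2\,\dd t=2\bigl(\Lambda^{a_0}+\ell_v(x(\Lambda^{a_0}))\bigr)\quad\text{is tame}.
\end{equation}

\emph{5. Moving a straight arc towards the origin.}
Apply Step~3 again, with $B$ a large multiple of $1/\eta$. Choose an integer $j\geq2$ with $3a/\eta\leq1/j\leq6a/\eta$, and put $R:=\Lambda^{1/j}$. If the multiple is large enough, all times and norms below are at most $\Lambda^{Ba}$.

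By \eqref{eq:defect}, the interval $[0,R^{4s+2}]$ contains an interval $[T,T+R]$ on which the integral of $|w+v|^2$ is at most $R^{-4s}$. Rescale this arc to unit length, and use Gronwall's inequality and \eqref{eq:ballbox}. We find
\begin{equation}\label{eq:arc}
 d_G\bigl(x(T+t),x(T)\exp(-tv)\bigr)\leq C/R,\qquad0\leq t\leq R.
\end{equation}
Take $z:=-\bar\sigma(T)$, and apply \eqref{eq:all} to $h:=\beta_0\sigma(T)^{-1}$. Let $g$ be the first component of $h$, and set $\beta:=g\,x(T)$. This is the first component of $\beta_0\zeta(T)$, so $|\beta|\leq\Lambda^{3a}\leq R^\eta$. We have $l(h)=\ell_v(g)$ and $-(T+t)\leq\ell_v(x(T+t))$. Hence \eqref{eq:realized} gives
\[
 d_G\bigl(x(\Lambda),g\,x(T+t)\bigr)\leq\Lambda+\ell_v\bigl(g\,x(T+t)\bigr)+\Lambda^{-c},\qquad0\leq t\leq R.
\]
By \eqref{eq:arc}, this implies \eqref{eq:straight} with error $\Lambda^{-c}+C/R$. The error is at most $\Lambda^{-1/J}$ for a large ordinary integer $J\geq j$, and we have reached a contradiction.
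\end{proof}

\section{Linear upper bounds at most points}

In the next statement, $U$ plays the role of a rescaled distance function. Condition \eqref{eq:ray} is the information provided by Proposition~\ref{prop:straight}, while \eqref{eq:bad} says that the corresponding linear upper bound fails. A hypersurface would contain about $R^{D-1}$ separated points, so the conclusion is a gain of a power of $R$.

\begin{proposition}[Counting exceptional points]\label{prop:count}
There exist $\eta,\kappa_0\in(0,1)$ and $R_0$, depending only on $G$, with the following property. Let $R\geq R_0$, $W:=R^\eta$ and $1/W\leq\varepsilon\leq1$. Let $U:\B(10R)\to\R$ be a function, and let $Y\subset\B(R)$ be a $1$-separated set on which $|U|\leq1$. Suppose that for every $y\in Y$ there exist a unit vector $v_y$, $\beta_y\in\B(W)$ and $h_y\in\B(3)$ such that
\begin{equation}\label{eq:ray}
 U(yg)\leq U(y)+\ell_{v_y}(\xi)+d_G(\xi,g)+\varepsilon
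\end{equation}
for all $g\in\B(9R)$ and all $\xi=\beta_y\exp(-tv_y)$ with $0\leq t\leq R$, and
\begin{equation}\label{eq:bad}
 U(yh_y)\geq U(y)+\ell_{v_y}(h_y)+6\varepsilon.
\end{equation}
Then $\#Y\leq R^{D-1-\kappa_0}$.
\end{proposition}

The proof uses the following lemma twice. It says that a nearly flat set has a small projection if its height increases strictly along vertical steps. The reason is that $N$ such steps cover a distance of order $\sqrt N$ only. We write $\ell:=\ell_{e_1}$ and $\nu:=\nu_{e_1}$.

\begin{lemma}\label{lem:decay}
Let $\vartheta\in(0,1)$, and let $g_1,g_2\in\ker\ell$ satisfy $\pi(g_1g_2)=0$. There exist $\lambda,p\in(0,1)$ and $C$ with the following property. Let $0<r_0\leq r_1$ and $a>0$, and let $Y$ be a finite subset of a ball of radius $r_1$. Suppose that, for all $y,y'\in Y$,
\begin{enumerate}[label=\textup{(\alph*)}]
\item $|\ell(y)-\ell(y')|\leq\lambda\max\{d_G(y,y'),r_0\}$;
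\item $\ell(y')\geq\ell(y)+a$ if $y^{-1}y'\in\delta_r\B(g_i,c_0)$ for some $i\in\{1,2\}$ and $r\in[r_0,r_1]$.
\end{enumerate}
Then
\begin{equation}\label{eq:decay}
 \nu\bigl(Y\B(r_0)\bigr)\leq Cr_1^{D-1}\Bigl[\Bigl(\frac{r_0}{r_1}\Bigr)^{2-\vartheta}\Bigl(1+\frac{\osc_Y\ell}{a}\Bigr)\Bigr]^p.
\end{equation}
\end{lemma}

The left-hand side is always at most $Cr_1^{D-1}$, so the lemma remains true when $p$ is decreased.

\begin{proof}
We shall choose a small $\theta>0$ first, and then $\lambda$ and $p$ in terms of $\theta$.

\emph{1. A graph and its cubes.}
Let $Y_0$ be a maximal $r_0$-separated subset of $Y$. By (a), $\ell|_{Y_0}$ extends to a $\lambda$-Lipschitz function $\varphi$ on $G$. The set $\Gamma:=\{\ell=\varphi\}$ contains $Y_0$. If $\lambda\leq1/3$, it meets the $e_1$-line through any point $x$ in exactly one point $\hat x$, and
\begin{equation}\label{eq:lift}
 d_G(x,\hat x)\leq\lambda\,d_G(\hat x,z)\leq2\lambda\,d_G(x,z)\qquad\text{for }z\in\Gamma,\ x\in z\ker\ell.
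\end{equation}
Hence $\nu$ defines a measure on $\Gamma$ for which balls of radius $r$ have measure comparable to $r^{D-1}$, with constants depending only on $G$.

Apply Section~\ref{sec:cubes} to $d_G/r_1$. Take for $\theta$ a power of $\theta_0$, and retain only the cubes whose size, measured by $d_G$, is of the form $\theta^kr_1\geq r_0$ with $k\geq0$. The \emph{children} of a cube of size $r$ are the cubes of size $\theta r$ that it contains. For a cube $\sQ$, set
\[
 Y_\sQ:=\{y\in Y:d_G(y,\sQ)\leq r_0\},\qquad H(\sQ):=a+\osc_{Y_\sQ}\ell,
\]
with the convention that $H(\sQ):=0$ if $Y_\sQ$ is empty. We claim that
\begin{equation}\label{eq:super}
 \sum_{\sQ'\text{ child of }\sQ}\nu(\sQ')H(\sQ')^p\leq\theta^{p(2-\vartheta)}\,\nu(\sQ)H(\sQ)^p.
\end{equation}
This implies the lemma. Indeed, the sum of $\nu(\sQ)H(\sQ)^p$ over the first generation is at most $Cr_1^{D-1}(a+\osc_Y\ell)^p$. In the last generation the sets $Y_\sQ$ cover $Y$, and the nonempty ones satisfy $H(\sQ)\geq a$ and $\nu(Y_\sQ\B(r_0))\leq C\nu(\sQ)$. Iterating \eqref{eq:super} thus gives \eqref{eq:decay}.

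We always have $H(\sQ')\leq H(\sQ)$. If $Y_{\sQ'}$ is empty for some child, then the left-hand side of \eqref{eq:super} is at most $(1-\theta^{D-1}/C)\nu(\sQ)H(\sQ)^p$, which suffices for small $p$. We may therefore assume that $Y_{\sQ'}$ is nonempty for every child.

\emph{2. Vertical chains.}
Let $r$ be the size of $\sQ$, fix $z\in\sQ$, and put $\Pi:=z\ker\ell$. If $\lambda$ is small enough, \eqref{eq:lift} gives $d_G(x,\hat x)\leq\theta r$ for all points $x\in\Pi$ considered below. There is then a constant $C_1$, depending only on $G$, such that $Y_{\sQ'}\subset\B(x,C_1\theta r)$ whenever $\hat x$ lies in the closure of the child $\sQ'$. These closures cover $\sQ$. For $x\in\Pi$ with $\hat x\in\sQ$, we can thus define $f(x)$ and $F(x)$ as the minimum and the maximum of $\ell$ on $Y_\sQ\cap\B(x,C_1\theta r)$. We have
\begin{equation}\label{eq:child}
 H(\sQ')\leq F(x)-f(x)+a\qquad\text{if }\hat x\in\sQ'.
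\end{equation}

Choose $C_2\geq1$, independent of $\theta$, such that $\B(C_1)\,\delta_{C_2}(g_i)\,\B(C_1)\subset\delta_{C_2}\B(g_i,c_0)$ for $i=1,2$. Put $\rho:=C_2\theta r$, which belongs to $[r_0,r_1]$ for small $\theta$. By (b), we have $f(x\,\delta_\rho g_i)\geq F(x)+a$ whenever both sides are defined. Using this twice, with $g:=\delta_\rho(g_1g_2)$, we obtain
\begin{equation}\label{eq:step}
 F(x)-f(x)+a\leq f(xg)-f(x),
\end{equation}
provided that $x$, $x\,\delta_\rho g_1$ and $xg$ all project into $\sQ$.

Let $N:=\lfloor\theta^{-2+\vartheta/4}\rfloor$. Since $\pi(g)=0$, we have $|g^j|\leq C\sqrt N\rho\leq C\theta^{\vartheta/8}r$ for $|j|\leq N$. For a large constant $C_3$, independent of $\theta$, set
\[
 \Pi_i:=\{x\in\Pi:d_G(\hat x,\Gamma\setminus\sQ)>iC_3\theta^{\vartheta/8}r\},\qquad i=1,2.
\]
Then $\Pi_2g^{-j}\subset\Pi_1$ for $0\leq j<N$. Moreover, for $x\in\Pi_1$, inequality \eqref{eq:step} applies at each of the points $xg^j$. Summing, we get
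\[
 \sum_{j=0}^{N-1}(F-f+a)(xg^j)\leq H(\sQ),\qquad x\in\Pi_1.
\]
Right multiplication by $g$ preserves the Haar measure of $\Pi$. Integration over $\Pi_1$ therefore yields
\begin{equation}\label{eq:mean}
 \int_{\Pi_2}(F-f+a)\,\dd\nu\leq\nu(\sQ)H(\sQ)/N.
\end{equation}

\emph{3. Conclusion.}
By \eqref{eq:child}, \eqref{eq:mean} and \eqref{eq:smallbdry}, the children with $H(\sQ')>\theta^{2-\vartheta/2}H(\sQ)$ occupy a fraction at most $2\theta^{\vartheta/4}+C\theta^{\varsigma\vartheta/8}$ of $\sQ$. Fix $\theta$ so that this is at most $\vartheta/4$. The left-hand side of \eqref{eq:super} is then bounded by
\[
 \Bigl[\bigl(1-\tfrac\vartheta4\bigr)\theta^{p(2-\vartheta/2)}+\tfrac\vartheta4\Bigr]\nu(\sQ)H(\sQ)^p.
\]
Since $(1-\vartheta/4)(2-\vartheta/2)>2-\vartheta$, comparison of the derivatives at $p=0$ proves \eqref{eq:super} for small $p$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:count}]
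With $o$ as in Lemma~\ref{lem:open}, set
\[
 g_0:=\exp(-e_1)\,o,\qquad g_\pm:=\exp(-e_1\mp e_2/2)\,o.
\]
Let $\lambda,p$ be constants for which Lemma~\ref{lem:decay} holds, with $\vartheta:=1/(2s)$, for both pairs $(g_+,g_-)$ and $(g_0,g_0)$. Put
\[
 \gamma:=p/(32m),\qquad\alpha:=R^{-\gamma},\qquad\rho:=R^{1/2}.
\]
The exponent $\eta\leq\gamma/4$ will be fixed at the end. All limits below are taken as $R\to\infty$, and are uniform in the remaining data. After dividing $Y$ into at most $CW^m$ parts, we may assume that $|v_y-v_{y'}|\leq1/W$ for all $y,y'\in Y$.

\emph{1. Intersections with lines.}
Let $n$ be a unit vector within $2/W$ of all the $v_y$, and let $r\leq R$. We claim that every $n$-line meets $Y\B(r)$ in a set of length at most $C(r+W)$.

Suppose that $yb=y'b'\exp(tn)$ with $y,y'\in Y$, $b,b'\in\B(r)$ and $C_1(r+W)\leq t\leq R$. Put $g:=y^{-1}y'=b\exp(-tn)b'^{-1}$ and $\xi:=\beta_y\exp(-tv_y)$. If $C_1$ and $R$ are large, both $\delta_{1/t}g$ and $\delta_{1/t}\xi$ are within $1/8$ of $\exp(-n)$. Then \eqref{eq:ray} gives $U(y')\leq U(y)+W-3t/4+1$, which contradicts $|U|\leq1$ on $Y$. Since $Y\B(r)\subset\B(2R)$, the claim follows. In particular,
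\begin{equation}\label{eq:tube}
 \vol(Y\B(r))\leq CrR^{D-1},\qquad W\leq r\leq R.
\end{equation}

\emph{2. Anisotropic rescaling.}
Let $n$ be as in Step~1, let $\tau\leq1/W$, and let $Y'\subset Y$ be a set on which $|v_y-n|\leq\tau$. After a rotation, $n=e_1$. Write $\Phi:=\Phi_{e_1,\tau}$. We claim that, for $y,y'\in Y'$,
\begin{equation}\label{eq:flat}
 |\ell(y)-\ell(y')|\leq C\tau^{1/s}r\qquad\text{if }\ |\Phi^{-1}(y^{-1}y')|\leq r,\quad W/\tau\leq r\leq R/2.
\end{equation}
Write $y^{-1}y'=\delta_r\Phi z$ with $|z|\leq1$, and let $\xi:=\beta_y\exp(-2rv_y)$. In exponential coordinates,
\[
 \delta_{1/r}(\xi^{-1}y^{-1}y')=\exp(2v_y)\,\delta_{1/r}(\beta_y^{-1})\,\Phi z=\exp\bigl((2+\ell(z))e_1\bigr)+O(\tau).
\]
By \eqref{eq:ballbox}, $d_G(\xi,y^{-1}y')\leq2r+\ell(y^{-1}y')+C\tau^{1/s}r$. Now \eqref{eq:ray} gives $\ell(y^{-1}y')\geq-C\tau^{1/s}r$, and \eqref{eq:flat} follows by symmetry.

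Suppose in addition that $W/\tau\leq r_0\leq r_1\leq R/4$, and that $\Phi^{-1}Y'$ satisfies hypothesis (b) of Lemma~\ref{lem:decay} for one of our two pairs and some $a>0$. Then
\begin{equation}\label{eq:count}
 \#Y'\leq CW\,\frac{\vol(Y'\B(r_1))}{r_1}\,\Theta^p,\qquad
 \Theta:=\Bigl(\frac{r_0}{r_1}\Bigr)^{2-\vartheta}\Bigl(1+\frac{\tau^{1/s}r_1}{a}\Bigr).
\end{equation}
To see this, cover $\Phi^{-1}Y'$ by balls of radius $r_1$ centered at a maximal $r_1$-separated subset. By \eqref{eq:Phi}, their number is at most $C\vol(Y'\B(r_1))/\vol(\Phi\B(r_1))$. Let $Y''$ be the part of $Y'$ corresponding to one ball. By \eqref{eq:flat}, Lemma~\ref{lem:decay} applies to $\Phi^{-1}Y''$ for large $R$. As $\B(1/3)\subset\Phi\B(r_0)$, it gives
\[
 \nu(Y''\B(1/3))\leq C\,\Theta^p\vol(\Phi\B(r_1))/r_1.
\]
On the other hand, Step~1 gives $\#Y''\leq C\vol(Y''\B(1/3))\leq CW\nu(Y''\B(1/3))$. This proves \eqref{eq:count}.

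\emph{3. Points near which the direction varies.}
Call $y\in Y$ a \emph{ridge point} if there is $y^*\in Y$ with $d_G(y,y^*)\leq\rho$ and $|v_y-v_{y^*}|>\alpha$. Divide the ridge points into at most $C(W/\alpha)^{2m}$ classes, in each of which $v_y$ and $v_{y^*}$ vary by at most $\alpha/W$. Let $Y'$ be a class, and let $(v_+,v_-)$ be the pair $(v_y,v_{y^*})$ of one of its members. Set $\tau:=|v_+-v_-|\in(\alpha,1/W]$. After a rotation,
\[
 v_\pm=\sqrt{1-\tau^2/4}\;e_1\pm(\tau/2)e_2.
\]
We apply Step~2 with $r_0:=R^{3/4}$ and $r_1:=R/4$.

Let $y,y'\in Y'$ and $r\in[r_0,r_1]$. Use \eqref{eq:ray} at $y$ for the sign $+$, and at $y^*$ for the sign $-$. In both cases we obtain a point $\xi=\beta\exp(-rv)$, with $|\beta|\leq2\rho$, $|v|=1$ and $|v-v_\pm|\leq\tau/W$, such that
\begin{equation}\label{eq:two}
 U(y')\leq U(y)-r+d_G(\xi,y^{-1}y')+C\rho.
\end{equation}
Since $\rho/(\tau^2r_0)\to0$, the point $\delta_{1/r}\Phi^{-1}\xi$ tends to $\exp(-e_1\mp e_2/2)$. Assume that $\Phi^{-1}(y^{-1}y')\in\delta_r\B(g_\pm,c_0)$. For large $R$, Lemma~\ref{lem:open} then applies to $\xi^{-1}y^{-1}y'$, and gives
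\[
 d_G(\xi,y^{-1}y')\leq\ell(y^{-1}y')+r\langle v,e_1\rangle+2\rho+\tau^2r/32.
\]
Moreover, $1-\langle v,e_1\rangle=|v-e_1|^2/2\geq\tau^2/9$. Inserting these bounds in \eqref{eq:two}, we find
\[
 \ell(y^{-1}y')\geq\bigl(\tfrac19-\tfrac1{32}\bigr)\tau^2r-C\rho\geq a:=\tau^2r_0/16.
\]
This is hypothesis (b) for the pair $(g_+,g_-)$. Since $\vartheta\leq1/4$ and $\gamma\leq1/32$, we have
\[
 \Theta\leq C(r_0/r_1)^{1-\vartheta}\tau^{-2}\leq CR^{-1/8}.
\]
By \eqref{eq:count} and \eqref{eq:tube}, the number of ridge points is at most
\begin{equation}\label{eq:ridge}
 C(W/\alpha)^{2m}\,W\,R^{D-1-p/8}=CW^{2m+1}R^{D-1-p/16}.
\end{equation}

\emph{4. The remaining points.}
Cover the other points of $Y$ by balls of radius $\rho$, centered at a maximal $\rho$-separated subset of them. Divide the points in each ball into at most $CW$ classes on which $U$ varies by at most $\varepsilon$. Let $Y'$ be a class. The center of the ball is not a ridge point, so after a rotation $|v_y-e_1|\leq\alpha$ on $Y'$. We apply Step~2 with
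\[
 \tau:=W\alpha,\qquad r_0:=W^2/\tau,\qquad r_1:=\varepsilon/\tau^2.
\]
Since $W^4\alpha\leq1$, we have $\tau\leq1/W$ and $r_0\leq r_1\leq\rho$.

Let $y,y'\in Y'$ satisfy $\Phi^{-1}(y^{-1}y')\in\delta_r\B(g_0,c_0)$ with $r\in[r_0,r_1]$. Put $\xi:=\beta_y\exp(-rv_y)$ and $g:=y^{-1}y'h_{y'}$. We have $\delta_{1/r}\Phi^{-1}\xi\to\exp(-e_1)$ and $\delta_{1/r}\Phi^{-1}h_{y'}\to1$. Thus Lemma~\ref{lem:open} applies to $\xi^{-1}g$, and $d_G(\xi,g)\leq\ell(g)-\ell(\xi)+\varepsilon$. Furthermore,
\[
 \ell_{v_y}(\xi)-\ell(\xi)\leq\alpha W\leq\varepsilon,\qquad\ell(h_{y'})\leq\ell_{v_{y'}}(h_{y'})+\varepsilon,\qquad U(y)\leq U(y')+\varepsilon.
\]
Therefore \eqref{eq:ray} gives
\[
 U(y'h_{y'})\leq U(y')+\ell(y^{-1}y')+\ell_{v_{y'}}(h_{y'})+5\varepsilon.
\]
By \eqref{eq:bad} at $y'$, we get $\ell(y^{-1}y')\geq\varepsilon$. This is hypothesis (b) for the pair $(g_0,g_0)$, with $a=\varepsilon$. In this case
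\[
 \Theta\leq(W^3\tau)^{2-\vartheta}\cdot2\tau^{1/s-2}\leq2W^7\alpha^{1/(2s)}.
\]
No point belongs to more than $CW$ of the sets $Y'\B(r_1)$. Summing \eqref{eq:count} over all classes and using \eqref{eq:tube}, we bound the number of remaining points by
\begin{equation}\label{eq:rest}
 CW^9R^{D-1-\gamma p/(2s)}.
\end{equation}

Finally, add \eqref{eq:ridge} and \eqref{eq:rest}, and multiply by the initial factor $CW^m$. Since $p$ and $\gamma$ do not depend on $\eta$, the proposition follows with $\kappa_0:=\gamma p/(4s)$ when $\eta$ is small enough.
\end{proof}

\section{Proof of the main theorems}

Fix $\cK$, and choose a compact neighborhood $\cK'$ of $\cK$. Let $G$ be the group associated with $\cK'$ in Lemma~\ref{lem:action}. We take $r_*\leq1/2$ so small that $\cK'$ contains the $10r_*$-neighborhood of $\cK$ and the facts of Section~\ref{sec:measure} hold up to radius $10r_*$. Let $A\subset\cK$ be compact and nonempty, and write $u:=d_A$ and $V:=V_A$. No constant below depends on $A$.

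\begin{lemma}[An inequality of Kneser type]\label{lem:kneser}
There exist $\kappa_1,\Lambda_1,C>0$ such that, if $\Lambda\geq\Lambda_1$ and $0<\tau\Lambda^4\leq t\leq2r_*$, then
\[
 V(t)-V(t-\tau)\leq V(t-\tau+\Lambda^{-\kappa_1}\tau)-V(t-2\tau)+C\Lambda^{-\kappa_1}\tau\,\cM,
\]
where
\[
 \cM:=\sup_{1\leq R\leq\Lambda}\frac{\mu\{|u-t|\leq3R\tau\}}{R\tau}.
\]
\end{lemma}

\begin{proof}
Let $\eta,\kappa_0$ be given by Proposition~\ref{prop:count}, and let $J$ be given by Proposition~\ref{prop:straight} for this $\eta$. Set
\[
 \Sigma:=\{t-\tau<u\leq t\},\qquad U:=(u-t)/\tau,\qquad q*g:=q\cdot\delta_\tau g,\qquad\varepsilon:=\Lambda^{-\eta/J}.
\]
When Lemma~\ref{lem:action} is applied at scale $10\Lambda\tau$, the resulting errors in $U$ are at most $C\Lambda^2\tau$. This is less than $1/\Lambda$ for large $\Lambda_1$.

\emph{1. A segment at every point.}
Let $q\in\Sigma$. Take an arclength minimizer from $q$ to $A$, lift its initial arc of length $\Lambda\tau$ to $G$ using its control of unit norm, and dilate by $1/\tau$. We obtain a unit-speed curve $x:[0,\Lambda]\to G$ with $x(0)=1$ and $U(q*x(\Lambda))\leq U(q)-\Lambda+1/\Lambda$. Hence
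\[
 U(q*g)\leq U(q)-\Lambda+d_G(x(\Lambda),g)+2/\Lambda,\qquad|g|\leq\Lambda.
\]
The choice $g=1$ shows that $|x(\Lambda)|\geq\Lambda-1$. Proposition~\ref{prop:straight} now provides $R=\Lambda^{1/j}$ with $2\leq j\leq J$, a unit vector $v$ and $\beta\in\B(R^\eta)$ such that
\begin{equation}\label{eq:rayM}
 U(q*g)\leq U(q)+\ell_v(\xi)+d_G(\xi,g)+\varepsilon/2
\end{equation}
for all $g\in\B(9R)$ and all $\xi\in\beta\exp([-R,0]v)$.

\emph{2. The exceptional set.}
Let $Z_j$ be the set of $q\in\Sigma$ for which there exist $v,\beta$ as in \eqref{eq:rayM}, with $R=\Lambda^{1/j}$, and $h\in\B(3)$ such that $U(q*h)\geq U(q)+\ell_v(h)+7\varepsilon$. This set is relatively closed in $\Sigma$.

Let $q_0\in\Omega:=\{|u-t|\leq3R\tau\}$. Proposition~\ref{prop:count} applies to the function $g\mapsto U(q_0*g)$ and to any $1$-separated subset of $\{y\in\B(R):q_0*y\in Z_j\}$. Therefore
\[
 \vol\{y\in\B(R):q_0*y\in Z_j\}\leq CR^{D-1-\kappa_0}.
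\]
For each $y\in\B(R)$, the set $Z_j*y^{-1}$ is contained in $\Omega$ and has measure at least $\mu(Z_j)/2$. Integrating over $q_0\in\Omega$ and using Fubini's theorem, we obtain
\[
 \mu(Z_j)\leq CR^{-1-\kappa_0}\mu(\Omega)\leq C\Lambda^{-\kappa_0/J}\tau\cM.
\]
Put $\kappa_1:=\min\{\kappa_0,\eta\}/(6J)$ and $\omega:=\Lambda^{-\kappa_1}$. We have shown that, for all $q\in\Sigma$ outside a set of measure at most $C\omega\tau\cM$, there is a unit vector $v(q)$ with
\begin{equation}\label{eq:linear}
 u(q\cdot g)\leq u(q)+\ell_{v(q)}(g)+\omega^3\tau,\qquad|g|\leq3\tau.
\end{equation}
This condition is closed in $(q,v)$, so we may take $v(q)$ to be a Borel function.

\emph{3. An injective displacement.}
Take a maximal $\omega$-separated subset of the unit sphere of $\R^m$. For a unit vector $v$, let $\bar v$ be a nearest point of this net. Call $v$ \emph{ambiguous} if $\langle v,\bar v-w\rangle\leq3\omega^3$ for some other point $w$ of the net. In that case $|w-\bar v|\leq C\omega$, and $v$ is within $3\omega^2$ of the hyperplane bisecting $\bar v$ and $w$. Thus ambiguous vectors form a fraction at most $C\omega$ of the sphere. By averaging over rotations of the net, we may assume that $v(q)$ is ambiguous on a set of measure at most $C\omega\mu(\Sigma)$.

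Let $\Sigma'$ be the set of $q\in\Sigma$ for which \eqref{eq:linear} holds and $v(q)$ is not ambiguous. Then $\mu(\Sigma\setminus\Sigma')\leq C\omega\tau\cM$. On $\Sigma'$ define
\[
 T(q):=q\cdot\exp(-\tau\bar v(q)).
\]
The point $T(q)$ is joined to $q$ by a horizontal curve of length at most $\tau$. Together with \eqref{eq:linear}, this gives
\[
 t-2\tau<u(T(q))\leq t-\tau+\omega\tau.
\]

We claim that $T$ is injective. Suppose that $T(q)=T(q')$ with $q\neq q'$, so that $\bar v(q)\neq\bar v(q')$. Then $q'$ is within $C\tau^2\leq\omega^3\tau$ of $q\cdot g$, where $g:=\exp(-\tau\bar v(q))\exp(\tau\bar v(q'))$. By \eqref{eq:linear},
\[
 u(q')\leq u(q)-\tau\langle v(q),\bar v(q)-\bar v(q')\rangle+2\omega^3\tau<u(q).
\]
By symmetry $u(q)<u(q')$, which is absurd.

On each of the finitely many sets where $\bar v(q)$ is constant, $T$ has Jacobian $1+O(\tau)$. Hence
\[
 \mu(\Sigma')\leq(1+C\tau)\bigl(V(t-\tau+\omega\tau)-V(t-2\tau)\bigr).
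\]
The last factor is at most $\tau\cM$, and $\tau\leq\omega$. This proves the lemma.
\end{proof}

\subsection*{Proof of Theorem~\ref{thm:volume}}
Fix $r\leq r_*$. Applying the doubling property to balls centered at a maximal $r$-separated subset of $A$, we get $V(2r)\leq CV(r)$. For $0<t<2r$, set
\[
 \psi(t):=\min\{t,2r-t\},\qquad a(t,\tau):=\frac{V(t)-V(t-\tau)}{\tau}.
\]
Given $h_0\in(0,r)$, consider the finite quantity
\[
 N:=\sup\{\psi(t)\,a(t,\tau):\ 0<t<2r,\ h_0\leq\tau\leq\psi(t)\}.
\]
We claim that $N\leq CV(2r)$, with $C$ independent of $h_0$.

Fix $t$, write $\psi:=\psi(t)$, and let $L$ be a large constant. For $\tau\leq\psi/L$, put $\Lambda:=(\psi/\tau)^{1/4}$ and $\omega:=\Lambda^{-\kappa_1}$. Consider the numbers $\tau'=\tau/2-i\omega\tau$, where $i$ is an integer in $[0,\omega^{-1/2}]$. The corresponding intervals $(t-\tau',t-\tau'+\omega\tau]$ are disjoint subsets of $(t-\tau,t]$. We can therefore choose $\tau'$ so that
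\[
 (\tfrac12-\sqrt\omega)\tau\leq\tau'\leq\tfrac12\tau,\qquad V(t-\tau'+\omega\tau)-V(t-\tau')\leq\sqrt\omega\,\bigl(V(t)-V(t-\tau)\bigr).
\]
Lemma~\ref{lem:kneser}, applied with $\tau'$ and $\Lambda$, now gives
\[
 2\bigl(V(t)-V(t-\tau')\bigr)\leq(1+\sqrt\omega)\bigl(V(t)-V(t-\tau)\bigr)+C\omega\tau\cM.
\]
Suppose that $\tau'\geq h_0$. For large $L$ we have $7\Lambda\tau'\leq\psi/2$, so the definition of $N$ gives $\cM\leq CN/\psi$. Also $a(t,\tau)\leq N/\psi$. Dividing by $2\tau'$, we find
\begin{equation}\label{eq:iterate}
 \psi\,a(t,\tau')\leq\psi\,a(t,\tau)+C(\tau/\psi)^{\kappa_1/8}N.
\end{equation}

Start from $\tau_0:=\psi/L$, and set $\tau_{k+1}:=\tau_k'\in[\tau_k/3,\tau_k/2]$. As long as $\tau_k\geq h_0$, summing \eqref{eq:iterate} gives
\[
 \psi\,a(t,\tau_k)\leq LV(2r)+CL^{-\kappa_1/8}N.
\]
For $h_0\leq\tau\leq\tau_0$ there is $k$ with $\tau\leq\tau_k\leq3\tau$, and then $a(t,\tau)\leq3a(t,\tau_k)$. For $\tau\geq\tau_0$ we simply have $\psi\,a(t,\tau)\leq LV(2r)$. Thus
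\[
 N\leq3LV(2r)+CL^{-\kappa_1/8}N,
\]
and the claim follows by fixing $L$ large. Letting $h_0\downarrow0$, we see that $V$ is Lipschitz on $[r/2,3r/2]$ with constant $CV(r)/r$. This proves \eqref{eq:lip}.

For $h\leq r/L$, apply Lemma~\ref{lem:kneser} with $t=r+h$, $\tau=h$ and $\Lambda=(r/h)^{1/4}$. The Lipschitz bound gives $\cM\leq CV(r)/r$, and hence
\[
 V(r+h)-2V(r)+V(r-h)\leq V(r+\Lambda^{-\kappa_1}h)-V(r)+C\Lambda^{-\kappa_1}h\cM\leq C\Lambda^{-\kappa_1}\frac hr\,V(r).
\]
This is \eqref{eq:conc} with $\kappa:=\kappa_1/4$. For $h>r/L$, inequality \eqref{eq:conc} follows from \eqref{eq:lip}. \hfill\qed

\subsection*{Proof of Theorem~\ref{thm:spheres}}
We use Theorem~\ref{thm:volume} on a compact neighborhood of $\cK$, and decrease $r_*$ accordingly. In the setting of (i), let
\[
 A':=\{q'\in M:\ d_A(q')\leq r-2\rho,\ d(q,q')\leq6\rho\}.
\]
Since $d$ is a length distance, the compact set $A'$ is nonempty, and $d_{A'}=d_A-r+2\rho$ on $B(q,2\rho)$. By \eqref{eq:lip} for $A'$ at radius $2\rho$, and by doubling,
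\begin{equation}\label{eq:local}
 \mu\bigl(\{|d_A-r|\leq h\}\cap B(q,2\rho)\bigr)\leq C\,\frac h\rho\,\mu(B(q,\rho)),\qquad0<h\leq\rho/2.
\end{equation}

The functions $f_h:=\min\{1,(r-d_A)_+/h\}$ converge in $L^1_{\mathrm{loc}}$ to the indicator of $\{d_A<r\}$. Their horizontal gradients are bounded by $1/h$ and vanish outside $\{|d_A-r|\leq h\}$. The perimeter bound thus follows from \eqref{eq:local} by lower semicontinuity.

Next, let $\{q_i\}$ be a maximal $h$-separated subset of $\{d_A=r\}\cap B(q,\rho)$. The balls $B(q_i,h)$ cover this set, while the balls $B(q_i,h/2)$ are disjoint and contained in the set in \eqref{eq:local}. By doubling, $\sum_i\mu(B(q_i,h))/h\leq C\mu(B(q,\rho))/\rho$. Letting $h\downarrow0$ completes the proof of (i).

The upper bounds in (ii) follow by covering $S(q,r)$ with a bounded number of balls of radius $r/2$ centered on it. For the lower bounds, note that $B(q,4r)\setminus B(q,2r)$ contains a ball of radius $r$ when $r$ is small, so its measure is comparable to $\mu(B(q,r))$. The relative isoperimetric inequality in $B(q,4r)$ gives the lower bound for the perimeter.

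Finally, cover the compact set $S(q,r)$ by finitely many balls $B(q_i,\rho_i)$ that meet it, with $\rho_i\leq r/10$. Let $f_i$ be a $\rho_i^{-1}$-Lipschitz cutoff equal to $1$ on $B(q_i,\rho_i)$ and to $0$ outside $B(q_i,2\rho_i)$. The maximum $f$ of the $f_i$ and of the indicator of $B(q,r)$ is locally Lipschitz. It equals $1$ on $B(q,r)$ and vanishes outside $B(q,2r)$. The Poincar\'e inequality in $B(q,4r)$ gives
\[
 \mu(B(q,r))\leq Cr\int|Xf|\,\dd\mu\leq Cr\sum_i\frac{\mu(B(q_i,\rho_i))}{\rho_i},
\]
which is the lower bound for $\cH(S(q,r))$. \hfill\qed

\appendix

\section{Exchanging arcs of a colored curve}\label{app:split}

We use the theorem of Stromquist and Woodall \cite{SW}: given $k+1$ nonatomic probability measures on an interval and $c\in[0,1]$, there is a union of at most $k+1$ intervals to which each of them assigns mass $c$.

Let $f:\cI\to\R^k$ be Lipschitz, and let $\cJ\subset\cI$ be a finite union of nondegenerate intervals. Apply the theorem to the normalized restrictions to $\cJ$ of $\dd t$ and of $(L+f_i')\,\dd t$, where $L$ exceeds the Lipschitz constant of $f$. We obtain a set $E$, the intersection of $\cJ$ with a union of at most $k+1$ intervals, such that
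\begin{equation}\label{eq:SW}
 \int_Ef'=c\int_\cJ f'.
\end{equation}

\subsection*{Proof of Lemma~\ref{lem:split}}
Choose $k+1$ times as in \eqref{eq:simplex}. Let $\cI_1,\ldots,\cI_k$ be the intervals between consecutive ones, and let $d_\alpha$ be the increment of $f$ on $\cI_\alpha$. Every vector of norm at most $\rho_I$ is a combination of the $d_\alpha$ with coefficients bounded by $2k/K^3$.

Put $N_0:=2k\lceil K^2\rceil$. Using \eqref{eq:SW} repeatedly, divide each $\cI_\alpha$ into $N_0$ sets with disjoint interiors, on each of which $f'$ has integral $d_\alpha/N_0$. Each set is a union of at most $CK^2$ nondegenerate closed intervals. Taking one set from each $\cI_\alpha$, group them into $N_0$ \emph{shares} $\cJ=\cJ_1\cup\cdots\cup\cJ_k$.

Fix a share $\cJ$ and a coordinate vector $e\in\R^k$. For $\lambda\in[0,\rho_I]$ and large $K$, we have $\lambda e=\sum_\alpha c_\alpha d_\alpha/N_0$ with $|c_\alpha|\leq1/2$. Apply \eqref{eq:SW} to each $\cJ_\alpha$ with $c=1/2+c_\alpha$. The union $E(\lambda)\subset\cJ$ of the resulting sets satisfies
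\[
 \int_{E(\lambda)}f'=\lambda e+\frac12\int_\cJ f'.
\]
In each $\cJ_\alpha$ it is described by a nondecreasing list of $2(k+1)$ cut points, which we may take in $\cJ_\alpha$. The \emph{type} of $\lambda$ records, for each cut point, its color and the component of $\cJ_\alpha$ containing it. There are at most $K^{n'}$ types, where $n'\in\mathbb N$ depends only on $k$ and $n$.

Let $\Delta$ be the symmetric set of differences $\lambda-\lambda'$ of numbers of the same type. For such a pair, $E(\lambda)$ and $E(\lambda')$ are unions of corresponding, possibly degenerate, intervals whose endpoints have the same colors. At most $2k(k+1)$ of these intervals differ. Hence $(\lambda-\lambda')e$ is a sum of at most $2k(k+1)$ terms as in \eqref{eq:split}, with nonoverlapping intervals $[t_p,t_p']$ contained in $\cJ$.

Call $\rho\leq\rho_I$ a \emph{gap} for $(\cJ,e)$ if $\Delta\cap[\rho/K,\rho]$ is empty. Suppose that $r_1,\ldots,r_q$ are gaps with $r_{j+1}\geq Kr_j$. Consider the numbers
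\[
 \sum_{j=1}^q\frac{2a_jr_j}{K}\in[0,\rho_I],\qquad a_j\in\mathbb Z,\quad0\leq a_j\leq K/4.
\]
If $j$ is the last index at which two sequences $(a_j)$ differ, the distance between the corresponding numbers lies in $[r_j/K,r_j]$. All these numbers thus have different types. It follows that $(K/4)^q\leq K^{n'}$, and so $q\leq2n'$ when $K\geq16$.

Treating even and odd $i$ separately, we deduce that at most $4n'$ of the intervals $[\rho_i,\rho_{i+1}]$ contain a gap for $(\cJ,e)$. Take $I:=8kn'$. By averaging, there is $i<I$ such that, for at least half of the shares, $[\rho_i,\rho_{i+1}]$ contains no gap for any coordinate vector. Call these shares good.

We now approximate $z$ one coordinate at a time. While the remainder in the current coordinate has absolute value $\rho>\rho_i$, take an unused good share, and subtract an element of its set $\Delta$ with the sign of the remainder and with absolute value in $[\rho/K,\rho]$. Each step multiplies the remainder by a factor in $[0,1-1/K]$. Since $\rho_{i+1}\leq e^K\rho_i$, at most $\lceil K^2\rceil$ steps are needed for each coordinate, so there are enough good shares. Different shares have disjoint interiors, so all the intervals $[t_p,t_p']$ can be listed in increasing order. Their number is at most $k(k+1)N_0\leq K^3$ for large $K$, and \eqref{eq:split} holds. \hfill\qed

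\end{document}
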